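# A Mazur-type theorem for semistable abelian threefolds of Picard type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a number field k and a finite set S of places. Consider principally polarized abelian threefolds over k, semistable outside S, with geometric multiplication by the integers of an imaginary quadratic field K ⊄ k of odd discriminant. We prove that their rational torsion is uniformly bounded. If there are no further endomorphisms, the degrees of their rational cyclic isogenies are bounded too. The bounds cover all primes at once. For signature (n,1) and every n, we also prove ℓ-primary boundedness and finiteness of the set of endomorphism rings.

## 1. Introduction

### Known results

The torsion conjecture predicts that |A(k)_tors| is bounded in terms of dim A and the number field k. For elliptic curves, Manin [Man] bounded the ℓ-primary part for each fixed ℓ. Mazur [Maz] bounded torsion and prime isogeny degrees over ℚ, and Merel [Mer] bounded torsion over all number fields.

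In higher dimension the conjecture is open, apart from cases such as potentially good reduction, where a local argument suffices. The principal results for families are these.

- Cadoret and Tamagawa [CT] bound the ℓ-primary torsion, for fixed ℓ, in one-parameter families.
- Dimitrov and Ramakrishnan [DR2, Theorem A] treat a two-dimensional family. Let K have odd discriminant different from −3, and fix a prime ℓ inert in K. They consider non-CM principally polarized threefolds with multiplication by O_K that are semistable outside S. They show that A[ℓ^r] has no rational full flag for some r = r(ℓ,k,S). A variant replaces semistability by the triviality of a quadratic character.
- Uniform bounds are known over function fields [LY], and for semistable abelian varieties under a generalized Szpiro conjecture [U].

To my knowledge, no unconditional bound uniform in the prime was known for the threefolds of [DR2].

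### New results

**Theorem A.** *Let k be a number field and S a finite set of its finite places. There is a constant c(k,S) with the following property. Let A/k be a principally polarized abelian threefold, semistable outside S. Suppose that End(A_k̄) contains the ring of integers O_K of an imaginary quadratic field K of odd discriminant, with K ⊄ k. Then:*

*(a) |A(k)_tors| ≤ c(k,S).*

*(b) If End(A_k̄) = O_K, every Galois-stable finite cyclic subgroup of A(k̄) has order at most c(k,S).*

*If K ⊂ k, the same bounds hold for subgroups whose order has no prime factor split in K.*

This applies to Jacobians of Picard curves y³ = f(x), deg f = 4. For example:

**Corollary.** *Suppose √−3 ∉ k. As f ranges over the quartics with S-integral coefficients and S-unit discriminant, the k-rational torsion of the Jacobian of y³ = f(x) is bounded.*

The leading coefficient of f is unrestricted. These Jacobians can have toric degeneration at arbitrarily many prescribed primes, so reduction at a fixed good prime is not available (see §7).

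Theorem A is deduced from a result valid in all dimensions. Fix K of odd discriminant −D, and put O = O_K. For k ⊃ K and n ≥ 1, let 𝒜_n(k,S) be the class of principally polarized abelian varieties A/k of dimension n+1, with an action of O over k, such that:

- the Rosati involution induces conjugation on O;
- O acts on Lie A with signature (n,1);
- A is semistable outside S.

Let E/ℚ̄ be the elliptic curve with E(ℂ) = ℂ/O. Put Λ(A) = Hom_O(E, A_k̄). The polarizations make this a positive definite Hermitian O-lattice. Let A^E ⊂ A be the sum of the images of its elements.

**Theorem B.** *Let A range over 𝒜_n(k,S).*

*(i) There are only finitely many Hermitian lattices Λ(A), and only finitely many rings End(A_k̄), up to isomorphism.*

*(ii) For each prime ℓ there is an integer c with the following property. If A is not of CM type, P ∈ A[ℓ^∞], and O·P is Galois-stable, then ℓ^c P ∈ A^E.*

*(iii) For each prime ℓ, the order of A(k)[ℓ^∞] is bounded.*

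Part (i) is Coleman's finiteness conjecture for the class 𝒜_n(k,S). All constants here are ineffective, and I do not remove their dependence on S.

### Method and credit

The key idea is that of Dimitrov and Ramakrishnan [DR1]. Automorphic one-forms make the irregularity of a ball quotient exceed its dimension, and Faltings' theorem then shows that rational points are not dense. We carry this out on every subvariety of the ball quotient, in the tower of covers fixing one ℓ-adic vector. Our one-forms are the theta derivatives of Shimura [Sh].

Uniformity in the prime comes from going up one dimension. From a threefold with a rational subgroup of order p, we construct a fourfold B with Λ(B) = ⟨p⟩. All these fourfolds lie on one moduli space. They also lift through a tower of the above kind, for a fixed ℓ unrelated to p.

Several auxiliary ideas have precedents:

- The ℓ-adic compactness argument follows [CT].
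- The use of semistability to remove a multiplier follows [DR2].
- Gluing along torsion is classical, and Rémond [R] deduces torsion bounds from Coleman's conjecture in general.
- The elliptic curve attached to the determinant of a threefold is studied in [FG].

## 2. Standard facts

We regard number fields as subfields of ℚ̄ ⊂ ℂ, and write G_k for the absolute Galois group. We use three results repeatedly.

**(F)** Let X be a smooth projective geometrically irreducible variety over a number field. If h⁰(X,Ω¹) > dim X, its rational points are not Zariski dense. This is Faltings' theorem [F2] applied to the Albanese map; see [DR1, §4].

**(H)** A number field has only finitely many extensions of bounded degree unramified outside a given finite set (Hermite–Minkowski).

**(G)** If A is semistable at w ∤ ℓ, then (σ−1)² = 0 on T_ℓA for every σ in an inertia group at w (Grothendieck).

**Lemma 2.1.** *Given k, S and g, there is one finite extension of k over which all geometric homomorphisms between abelian varieties over k of dimension at most g, semistable outside S, are defined.*

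*Proof.* Galois acts on a lattice of such homomorphisms through a finite subgroup of GL_m(ℤ), with m ≤ 4g². The order of this subgroup is bounded. By (G), inertia outside S acts unipotently, hence trivially. Apply (H). ∎

**Lemma 2.2.** *If A/k has potentially good reduction everywhere, |A(k)_tors| is bounded in terms of dim A and [k:ℚ].*

*Proof.* A has good reduction everywhere over k(A[15]). Reduce at a place above 2 and a place above 3, and use the Weil bounds. ∎

## 3. Theta one-forms

### The moduli space

Let (L,h) be a unimodular Hermitian O-lattice of signature (n,1), with h linear in the first variable. Put V = L⊗ℚ and Γ = U(L). Let Γ(N) denote the principal congruence subgroups. The alternating form

⟨u,v⟩ = tr(h(u,v)/√−D)

is unimodular on L.

Let 𝔹 be the ball of negative complex lines x ⊂ V_ℝ. Let J_x be the complex structure equal to i on x^⊥ and to −i on x. Then A_x = (V_ℝ,J_x)/L is principally polarized, with positive Hermitian form H_x satisfying Im H_x = ⟨ , ⟩.

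Every member of 𝒜_n(k,S) is of this form over ℂ, for one of finitely many L. The quotients Γ\𝔹 are the components of the coarse moduli space. Evaluation at 1 gives an isometry

Λ(A_x) = L ∩ x^⊥.  (3.1)

As holomorphic bundles on 𝔹, we have Lie A_x = (V_ℝ/x) ⊕ x^*. Hence, equivariantly for SU(V_ℝ),

det(Lie A_x)^* ≅ x^{⊗2},  T_x𝔹 = Hom(x, V_ℝ/x).  (3.2)

We identify V_ℝ/x with x^⊥.

### The forms

Since D is odd,

tr(α) ≡ tr(α/√−D) (mod 2) for all α ∈ O.  (3.3)

Therefore χ(β) = (−1)^{h(β,β)} is a Γ-invariant semicharacter of (L,⟨ , ⟩). Up to a scalar, there is a unique nonzero J_x-holomorphic function ϑ_x on V_ℝ satisfying

ϑ_x(v+β) = χ(β) exp(πH_x(v,β) + πH_x(β,β)/2) ϑ_x(v)  (β ∈ L).

To normalize it, fix a symplectic basis of L. This gives a period matrix τ = τ(x) and holomorphic coordinates z₁,…,z_{n+1} on Lie A_x. Take

ϑ_x(z) = exp((π/2) ᵗz (Im τ)⁻¹ z) θ(z,τ),

where θ is Riemann's theta function with the half-integral characteristic corresponding to χ.

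By (3.2) and the simple connectivity of 𝔹, there is a holomorphic section s(x) ∈ x with s² = dz₁∧…∧dz_{n+1}. For t ∈ V_ℝ and ξ ∈ T_x𝔹, put u = ξ(s(x)) ∈ x^⊥ and define

ω_t(ξ) = exp(−πH_x(t,t)/2) · (∂_uϑ_x(t) − πH_x(u,t)ϑ_x(t)).  (3.4)

Write the coordinate vector of t as z = τt′+t″, where t′ and t″ are real and independent of x. Then (3.4) equals

exp(πi t′·z) · (∂_uθ(z,τ) + 2πi(u·t′)θ(z,τ)).

So ω_t is a holomorphic one-form on 𝔹. The functional equation of ϑ_x gives

ω_{t+β} = χ(β) e^{πi⟨t,β⟩} ω_t  (β ∈ L).  (3.5)

The classical theta transformation law says that ϑ_x·(dz₁∧…∧dz_{n+1})^{1/2} is invariant, up to an eighth root of unity, under symplectic automorphisms of L preserving χ. Thus there is a character ε: SU(L) → μ₈ such that

γ^*ω_{γt} = ε(γ) ω_t.  (3.6)

**Lemma 3.1.** *The character ε extends to a continuous character ε̂: ∏_r SU(L_r) → μ₈, the product being over all primes. If n ≥ 3, then ε̂ is trivial on every unipotent element of every SU(L_r).*

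*Proof.* The first assertion is the usual congruence property of unitary theta multipliers. We recall its derivation.

In Weil's formulation [W], our theta function is obtained by applying the theta distribution to φ_∞⊗φ_f in the adelic Weil representation. Here φ_∞ is a Gaussian, and φ_f spans the line on which L⊗ℤ̂ acts through χ. The distribution is invariant under the rational symplectic group.

By [GR, Proposition 3.1.1], the adelic metaplectic extension splits continuously over the unitary group, compatibly with the splitting over rational points. The group ∏ SU(L_r) preserves χ, so it acts on ℂφ_f by a continuous character. The splitting over SU(V_ℝ) is unique, as this group has no nontrivial continuous characters. It is therefore the splitting given by the square root in (3.2). Invariance of the distribution now shows that ε is the restriction of a continuous character ε̂. By strong approximation SU(L) is dense in ∏ SU(L_r), so ε̂⁸ = 1.

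For odd r, a unipotent element topologically generates a pro-r group, so ε̂ kills it.

The prime 2 is unramified in K. We show that SU(L₂) has no nontrivial continuous character. Its reduction G is SL_{n+1}(𝔽₂) or SU_{n+1}(𝔽₂), which is perfect for n ≥ 3. The higher congruence quotients are copies of the Lie algebra. So it suffices to show that the Lie algebra has no nonzero G-invariant linear form.

After extension of scalars, such a form is a matrix X, taken modulo scalars, with gXg⁻¹−X scalar for all g ∈ G. This scalar is an additive character of G, hence zero. By Schur's lemma X is scalar. ∎

**Lemma 3.2.** *Let γ ∈ ker ε and t ∈ V. If β = γt−t lies in L and h(t,β) ∈ O, then γ^*ω_t = ω_t.*

*Proof.* The equality h(t+β,t+β) = h(t,t) and (3.3) give h(β,β) ≡ ⟨t,β⟩ mod 2. Apply (3.5) and (3.6). ∎

In particular, for t ∈ V, the form ω_t descends to Y(N) = Γ(N)\𝔹 when N is sufficiently divisible. For n ≥ 2, holomorphic one-forms on Y(N) extend to any smooth projective compactification ([P]; see also [DR1, §2.1]).

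## 4. One-forms on covers of a subvariety

Let Z ⊂ Γ\𝔹 be an irreducible closed subvariety. Let Z̃ ⊂ 𝔹 be an irreducible analytic component of its preimage, and Γ_Z the stabilizer of Z̃. For N ≥ 3, let Z_N be the image of Z̃ in Y(N). Put

V₀ = {v ∈ V : v ⊥ x for all x ∈ Z̃},  V₁ = V₀^⊥,  L_j = L ∩ V_j.

The space V₀ is positive definite, so V = V₀ ⊕ V₁. In this section we assume dim Z > 0.

**Lemma 4.1.** *A finite-index subgroup of Γ_Z fixes no nonzero vector of V₁ and preserves no nonzero proper K-subspace of V₁.*

*Proof.* Let V^f be the K-space of vectors with finite Γ_Z-orbit. It is the space of monodromy invariants on a finite étale cover of the smooth locus of Z₃. By the theorem of the fixed part [De1, 4.1.2], J_x preserves V^f_ℝ, and its restriction is independent of x ∈ Z̃.

Thus either x ⊂ V^f_ℝ or x ⊥ V^f. In the first case x is the (−i)-eigenspace of a constant operator, contradicting dim Z > 0. Hence V^f ⊂ V₀, which proves the first assertion.

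Suppose that U is a nonzero proper stable K-subspace of V₁. If U is degenerate, its radical is an isotropic K-line. The subgroup acts on this line through the finite group O^×. If U is nondegenerate, then U or its orthogonal complement in V₁ is positive definite. The subgroup acts on that space through a finite group. Both cases contradict the first assertion. ∎

Define the finite-index subgroup

Δ = {γ ∈ Γ_Z : det γ = 1, γ|V₀ = 1, ε(γ) = 1}.

Fix a prime ℓ and a nonzero vector e ∈ L_{1,ℓ} = L₁⊗ℤ_ℓ. Put

Δ_a = {γ ∈ Δ : γe ≡ e mod ℓ^a}.

We identify V_{1,ℓ}/L_{1,ℓ} with the ℓ-primary torsion of the real torus 𝕋 = V_{1,ℝ}/L₁.

**Lemma 4.2.** *Let Δ′ ⊂ Δ have finite index. There is α ∈ O_ℓ such that the orbits Δ′·ℓ^{−2b}αe become dense in 𝕋 as b → ∞. That is, they meet any given nonempty open set for all large b.*

*Proof.* Let M be the closure of Δ′ in GL(L_{1,ℓ}), and let 𝔪 be its ℓ-adic Lie algebra. Invariants commute with extension of scalars. So Lemma 4.1 shows that 𝔪v ≠ 0 for every nonzero v ∈ V_{1,ℓ}.

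For nonzero φ ∈ Hom(L₁,ℤ), consider the closed set

Ω_φ = {(α,g) ∈ O_ℓ×M : φ(𝔪αge) = 0}.

Suppose it has an interior point (α₀,g₀). Then, for some open subgroup M′ ⊂ M, the functional φ kills the K_ℓ-span U of 𝔪M′g₀e. This space is nonzero and M′-stable. The rational functionals killing U form a nonzero proper K-subspace of the dual of V₁, stable under a finite-index subgroup of Δ′. This contradicts Lemma 4.1.

By Baire's theorem, we can choose (α,g) outside all the Ω_φ. Put e′ = αge.

Choose a ℤ_ℓ-lattice 𝔪₀ in 𝔪 with 𝔪₀ ⊂ ℓ²End(L_{1,ℓ}) and exp(𝔪₀) ⊂ M. For X ∈ 𝔪₀,

exp(ℓ^bX) ≡ 1 + ℓ^bX (mod ℓ^{2b}).

The groups M and Δ′ have the same orbits on torsion points. Hence the orbit in question contains a coset of the finite subgroup

F_b = ℓ^{−b}𝔪₀e′ mod L_{1,ℓ}.

A nonzero character φ ∈ Hom(L₁,ℤ) of 𝕋 is trivial on F_b only if φ(𝔪₀e′) ⊂ ℓ^bℤ_ℓ. This fails for large b. By Weyl's criterion, the groups F_b and their cosets equidistribute. ∎

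**Proposition 4.3.** *Let W_a be the span of the restrictions to Z̃ of those ω_t, t ∈ V, that are Δ_a-invariant. Then dim W_a → ∞.*

*Proof.* The spaces W_a increase with a. Suppose their union is finite-dimensional, hence equal to some W_c.

Choose a smooth point x ∈ Z̃ and a nonzero tangent vector ξ there. Put Φ(t) = ω_t(ξ). The vector u = ξ(s(x)) is nonzero, and it lies in V_{1,ℝ} because Z̃ ⊂ ℙ(V_{1,ℝ}). Since V₀+V_{1,ℝ} is dense in V_ℝ, there is t₀ ∈ V₀ such that

ϑ_x is not identically zero on t₀+V_{1,ℝ}.  (4.1)

Apply Lemma 4.2 with Δ′ = Δ_c. Choose e_b ∈ L₁ congruent to αe modulo ℓ^{4b}, and put

t_b = t₀ + ℓ^{−2b}e_b.

For γ ∈ Δ_{4b}, the vector β = γt_b−t_b lies in ℓ^{2b}L₁, so h(t_b,β) ∈ O. By Lemma 3.2, the restriction of ω_{t_b} belongs to W_{4b} ⊂ W_c. It is therefore Δ_c-invariant. By (3.6),

Φ(γt_b) = Φ(t_b) for all γ ∈ Δ_c.

By (3.5), v ↦ |Φ(t₀+v)| is a continuous function on 𝕋. We have just shown that it is constant on each orbit Δ_c·ℓ^{−2b}αe. These orbits become dense, so the function is constant.

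Again by (3.5), v ↦ Φ(t₀+v) is a continuous section of a complex line bundle on 𝕋. Up to sign, its first Chern class is the nonzero form ⟨ , ⟩|L₁. The section must have a zero, so it vanishes identically. Thus

∂_uϑ_x(t) = πH_x(u,t)ϑ_x(t) for all t ∈ t₀+V_{1,ℝ}.

This coset is a complex affine subspace for J_x, and u is tangent to it. Differentiating antiholomorphically in the direction u gives H_x(u,u)ϑ_x(t) = 0 on the coset. This contradicts (4.1). ∎

## 5. The Diophantine consequence

To prove Theorem B we may enlarge k and S. We therefore assume that E and its O-action are defined over k, and that E has good reduction outside S.

Call a sequence A_i ∈ 𝒜_n(k,S) *generic in Z* if its moduli points lie in the irreducible closed subvariety Z, and every proper closed subset of Z contains only finitely many terms. Every infinite sequence has a generic subsequence: take a minimal closed set containing infinitely many terms.

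For a generic sequence, fix Z̃ and choose isomorphisms A_{i,ℂ} ≅ A_{x_i} with x_i ∈ Z̃. These identify A_i[ℓ^∞] with V_ℓ/L_ℓ.

**Proposition 5.1.** *Suppose dim Z > 0, and let e ∈ L_{1,ℓ}. Assume that for every a there is a number field over which the points ℓ^{−a}e ∈ A_i are rational for all large i. Then e = 0.*

*Proof.* Replacing A_i by A_i×E² replaces Z by its image under a finite map and V₀ by V₀⊕K². It leaves V₁ unchanged. So we may assume n ≥ 3.

Suppose e ≠ 0. By Proposition 4.3, for some a there are dim Z+1 forms ω_t that are Δ_a-invariant and linearly independent on Z̃. Choose N such that:

- these forms descend to Y(N);
- ε̂ factors through reduction modulo N;
- N is divisible by ℓ^a and by a prime r₀ ∤ 6|U(L₀)|.

Then Γ_Z∩Γ(N) ⊂ Δ_a. Let Δ̄ be the image of Δ_a in Γ/Γ(N).

Our forms extend to a compactification of Y(N), so they are regular on a smooth projective model of Z_N. Being Δ̄-invariant, they descend to regular forms on a smooth projective model of X = Z_N/Δ̄. By (F), X has no dense set of points over any number field. We will construct such a set.

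The variety Y(N) is a component of a fine moduli scheme. Choose a number field k₁ ⊃ k over which Y(N), Z_N and the action of Γ/Γ(N) are defined. Let y_i ∈ Z_N be the image of x_i. Let ρ_i denote the Galois action on A_i[N] = L/NL.

For σ ∈ G_{k₁}, the point σy_i represents A_i with its level structure changed by ρ_i(σ). It still lies in Y(N). Hence ρ_i(σ) is the reduction of some γ ∈ Γ, and σy_i = γ⁻¹y_i.

As σy_i ∈ Z_N, we have y_i ∈ Z_N∩γZ_N. For large i, genericity forces γZ_N = Z_N, that is, γ ∈ Γ(N)Γ_Z. So ρ_i takes values in the image of Γ_Z.

Next consider the homomorphism

Γ_Z → O^× × U(L₀),  γ ↦ (det γ, γ|L₀).

Its target is finite of order prime to r₀, and injects modulo r₀. So the homomorphism factors through reduction modulo r₀. At a place w ∉ S with w ∤ N, inertia acts on A_i[r₀] by elements of r₀-power order, by (G). The composite with ρ_i is therefore unramified at w. By (H), these composites all become trivial over one number field k₂.

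Over k₂ the characters ε∘ρ_i are defined. At the same places w, inertia acts on each T_rA_i, r | N, by unipotent elements of SU(L_r). By Lemma 3.1 the characters are unramified at w. By (H), they all become trivial over one number field k₃.

Finally, enlarge k₃ so that ℓ^{−a}e is rational for all large i. Then ρ_i(G_{k₃}) ⊂ Δ̄, so the image of y_i in X is k₃-rational. These images are Zariski dense by genericity. This is the required contradiction. ∎

**Corollary 5.2.** *In any generic sequence, Λ(A_i) = L₀ for all large i.*

*Proof.* If Z is a point, this is (3.1). Otherwise, suppose that equality fails along a subsequence. Then Λ(A_i) contains a vector e_i ∈ L₁∖ℓL₁, where ℓ is any fixed prime. Pass to a subsequence with e_i → e in L_{1,ℓ}. The limit is nonzero.

For fixed a and large i, the point ℓ^{−a}e = ℓ^{−a}e_i is the image of a point of E[ℓ^a] under a homomorphism E → A_i. By Lemma 2.1, it is rational over a number field independent of i. This contradicts Proposition 5.1. ∎

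## 6. Proof of Theorem B

Write A′ for the abelian subvariety complementary to A^E under the polarization. It has no nonzero proper O-stable abelian subvariety. Indeed, either such a subvariety or its complement in A′ would have signature (m,0), and would lie in A^E by (3.1).

Consequently the algebra End⁰_K(A′) of geometric K-linear endomorphisms is a division algebra. It acts on the one-dimensional conjugate eigenspace of Lie A′, so it is a field.

### Part (i)

If there were infinitely many lattices Λ(A), there would be a generic sequence with pairwise non-isometric lattices. This contradicts Corollary 5.2.

Now suppose there is a generic sequence with pairwise non-isomorphic endomorphism rings. We may assume Λ(A_i) = L₀, so that A_i′ has homology L₁. By Faltings' finiteness theorem [F1], we may also assume that each A_i has bad reduction at some place outside S. As A_i^E has potentially good reduction, the reduction of A_i′ there has a nonzero toric part.

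The rational character group of this torus is a K-space, say of dimension d. Lift the torus to the Raynaud extension. Its Lie algebra gives a subspace of Lie A_i′ of signature (d,d), so d = 1. The field End⁰_K(A_i′) acts on this character space, and therefore equals K.

Every rational endomorphism of A_i′ is the sum of a K-linear and a K-antilinear one. A nonzero antilinear endomorphism is an isogeny, since its kernel is O-stable. It exchanges the two eigenspaces of the Lie algebra. Hence End⁰(A_i′) = K when dim_K V₁ > 2.

When dim_K V₁ = 2, the same argument gives dim_ℚ End⁰(A_i′) ≤ 4. In this case J_{x_i}|V_{1,ℝ} lies in SU(V_{1,ℝ}). So End⁰(A_i′) contains the quaternion algebra commuting with SU(V₁), and hence equals it.

Finally, End⁰(A_i^E) = End_K(V₀). There are no nonzero homomorphisms between A_i^E and A_i′, because A_i′ is isotypic and has toric degeneration. Thus End⁰(A_{i,k̄}) is a subalgebra of End_ℚ(V) independent of i. So is its intersection with End(L), a contradiction.

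### Part (ii)

Suppose there are non-CM varieties A_i and points P_i, with O·P_i Galois-stable and ℓ^iP_i ∉ A_i^E. Pass to a generic subsequence with Λ(A_i) = L₀. By Lemma 2.1, extend k so that all homomorphisms among the A_i are defined over k.

A fixed positive multiple of the projection V → V₁ defines an endomorphism of every A_i. Its kernel has identity component A_i^E and a fixed number of components. Apply this endomorphism to P_i. Then take a suitable primary component and pass to a subsequence. We obtain a prime 𝔩 | ℓ of O and points P_i′ ∈ A_i′ such that O·P_i′ is Galois-stable and

O·P_i′ ≅ O/𝔩^{m_i},  with m_i → ∞.

Write P_i′ = ℓ^{−a_i}e_i with e_i ∈ L₁∖ℓL₁, so that a_i → ∞. We may assume e_i → e ≠ 0.

*Case dim Z > 0.* An inertia element at w ∉ S, w ∤ ℓ, acts on O·P_i′ by a scalar u. By (G), (u−1)² ∈ 𝔩^{m_i}.

Fix a. For large i, the point ℓ^{−a}e is a multiple of P_i′ and is killed by 𝔩^{2a}. It is therefore fixed by inertia once m_i ≥ 4a. Its field of definition has degree bounded in terms of a. By (H), these points are rational over one number field. This contradicts Proposition 5.1.

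*Case dim Z = 0.* Our identifications give k-isomorphisms of all the A_i with one variety A. In the limit, K_𝔩e is a Galois-stable line in V_ℓA′.

Put F = End⁰_K(A′). By [F1], V_ℓA′ is semisimple, with K-linear commutant F⊗ℚ_ℓ. Its components at the places of F above 𝔩 are therefore irreducible and pairwise non-isomorphic over K_𝔩. One of them must be our line. Each has dimension 2 dim A′/[F:ℚ] over the corresponding completion of F, so [F:ℚ] = 2 dim A′. Then A′, and hence A, is of CM type. This is a contradiction.

### Part (iii)

If A is of CM type, apply Lemma 2.2 to A. Otherwise use (ii), and apply Lemma 2.2 to A^E. ∎

## 7. Proof of Theorem A

### The determinant

Let ψ_p be the character by which Galois acts on T_pE, with values in (O⊗ℤ_p)^×. Let κ_p be the cyclotomic character.

**Lemma 7.1.** *Given k ⊃ K and S, there is a finite extension k′/k such that, for every A ∈ 𝒜₂(k,S) and every p,*

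*det_{O⊗ℤ_p}(T_pA) = ψ_pκ_p on G_{k′}.*

*Proof.* Enlarge k and S as in §5. On the identity eigenspace of K, the Hodge structure ∧³_K H₁(A,ℚ) has type (−2,−1). So does H₁(E,ℚ)(1). Hence the K-line

Hom_K(H₁(E,ℚ)(1), ∧³_K H₁(A,ℚ))

consists of Hodge classes.

By Deligne [De2, 2.9 and 2.11], these classes are absolutely Hodge, and Galois acts on them through a finite group, compatibly with all p-adic realizations. The determinant is therefore η_Aψ_pκ_p, for a character η_A: G_k → O^× independent of p. By (G), η_A is unramified outside S. Apply (H). ∎

### Gluing

**Proposition 7.2.** *Fix k ⊃ K and S. For all sufficiently large primes p, there is no A ∈ 𝒜₂(k,S) satisfying both of the following:*

- *Hom(E,A_k̄) = 0;*
- *A[p] contains a free O/p-module R of rank one on which G_k acts through a character ν: G_k → 𝔽_p^×.*

*Proof.* Enlarge k and S so that the conventions of §5 and the conclusion of Lemma 7.1 hold for the varieties under consideration. Let p be odd and unramified in k. Suppose that A and R exist.

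First, R is isotropic for the Weil pairing. Otherwise ν² = κ_p modulo p, which is impossible because κ_p maps onto 𝔽_p^×.

We thus have a filtration R ⊂ R^⊥ ⊂ A[p]. Its graded pieces are free of rank one over O/p. Galois acts on R by ν and on A[p]/R^⊥ by κ_pν⁻¹. By Lemma 7.1, it acts on

Q = R^⊥/R

by ψ_p. Hence every O-linear isomorphism φ: Q → E[p] is Galois-equivariant.

Both Q and E[p] are symplectic planes over 𝔽_p. Multiplying φ by α ∈ (O/p)^× multiplies its effect on the pairing by the norm of α. The norm is surjective, so we can choose φ to reverse the pairings. Put

𝒢 = {(y, φ(y mod R)) : y ∈ R^⊥} ⊂ (A×E)[p].

This subgroup is O-stable, Galois-stable and isotropic. It has order p⁴, so it is maximal isotropic. Therefore

B = (A×E)/𝒢

carries a principal polarization whose pullback is p times the product polarization. The O-action descends, with signature (3,1). Semistability is preserved by isogeny. Hence B ∈ 𝒜₃(k,S).

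Since 𝒢∩(0×E) = 0, the natural map j: E → B is an embedding. It pulls the polarization of B back to p times that of E. The quotient B/j(E) is isogenous to A, so every homomorphism E → B factors through j. Thus

Λ(B) = O·j,  with h(j,j) = p.

By Theorem B(i) for n = 3, this is possible for only finitely many p. ∎

### Conclusion

Let A be as in Theorem A, where now K may or may not lie in k.

*Suppose first that End(A_k̄) ≠ O_K.* Only (a) is at issue. Over the field of Lemma 2.1, A has a filtration by abelian subvarieties with geometrically simple quotients. It suffices to bound the torsion of each quotient. For elliptic curves this is Merel's theorem.

A simple factor B of dimension 2 or 3 occurs with multiplicity one, so K ⊂ End⁰(B). This inclusion is strict. In dimension 3 this is our assumption. In dimension 2 it is the classical fact that a complex abelian surface cannot have an imaginary quadratic field as its full endomorphism algebra.

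So End⁰(B) is a division algebra of dimension at least 4 > dim B. It cannot act on the rational character group of a nonzero toric part. Hence B has potentially good reduction everywhere, and Lemma 2.2 applies.

*Suppose now that End(A_k̄) = O_K.* Signature (3,0) would make A isogenous to E³. So, after conjugating the action ι if necessary, the signature is (2,1).

The trace of ι(α) on Lie A is 2α+ᾱ. It follows that

σ(ι(α)) = ι(σα) for σ ∈ G_k.  (7.1)

Thus the endomorphisms have field of definition kK. By Lemma 2.1, only finitely many K occur, and we may fix one. Over kK, the variety A belongs to 𝒜₂(kK,S), and A^E = 0.

Let C ⊂ A(k̄) be a G_k-stable subgroup of prime order p ∤ D. If p is inert in K, then R = O·C is free of rank one over O/p. The same holds for split p when K ⊄ k. Indeed, by (7.1) the annihilator of C in O is then stable under conjugation, so it equals pO.

In either case, G_{kK} acts on R through the 𝔽_p^×-valued character by which it acts on C. Proposition 7.2 therefore bounds p.

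For each of the finitely many remaining primes ℓ, Theorem B(ii) bounds the order of a Galois-stable cyclic ℓ-group. This proves (b), together with its version for K ⊂ k. In particular the exponent of the relevant rational torsion group is bounded. That group has at most six generators, so (a) follows. ∎

### Proof of the Corollary

The automorphism y ↦ ζ₃y gives an action of ℤ[ζ₃] on the Jacobian. Add the places above 3 to S, and let f(x,z) be the homogenization of f.

At w ∉ S, the binary quartic f has distinct roots modulo w. If its leading coefficient is a unit, the plane quartic y³z = f(x,z) has smooth reduction. Otherwise the reduction is

z·(y³ − f₃(x,z)) = 0,

a line and a smooth cubic meeting transversally in three points. In both cases the Jacobian is semistable at w, so Theorem A applies. ∎

For example, take the SL₂(ℤ)-translates of xz(x²−z²) with nonzero leading coefficient. They all have the same discriminant. Their leading coefficients ac(a²−c²) can be divisible by any prescribed integer. At every prime greater than 3 dividing this coefficient, the Jacobian has toric rank two.
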